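\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Convection with no-slip walls in 2D]{Heat transport and energy dissipation for two-dimensional convection with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
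In \cite{WD11}, Whitehead and Doering ruled out the ultimate scaling $\Nu\sim\Ra^{1/2}$ for two-dimensional Rayleigh--B\'enard convection between two stress-free plates. Their argument requires that no wall generate vorticity. We show that one stress-free plate is enough. If all the other walls are no-slip, then $\Nu\le C(\Ra^5\log\Ra)^{1/11}$ at every fixed Prandtl number, and there is no anomalous dissipation of kinetic energy. In a periodic layer, $\Nu=o(\Ra^{1/2})$ as soon as the slip length of the slippery plate is much larger than $\Ra^{-1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a two-dimensional fluid, heated from below and cooled from above, which adheres to one of the plates and slips along the other. The main example is the classical rigid--free problem, with a no-slip bottom and a flat stress-free top. Heat transport is measured by the Nusselt number $\Nu$, and the thermal forcing by the Rayleigh number $\Ra$. Kraichnan \cite{Kr62} and Spiegel \cite{Sp71} predicted an \emph{ultimate regime}, in which $\Nu\sim\Ra^{1/2}$ up to logarithms when the Prandtl number $\Pra$ is fixed; see the review \cite{LS24}. The upper bound $\Nu\lesssim\Ra^{1/2}$ of Howard \cite{Ho63} and of Doering and Constantin \cite{DC96} leaves room for such a regime.

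For two stress-free plates, Whitehead and Doering \cite{WD11} proved that $\Nu\lesssim\Ra^{5/12}$, and Ding {\it et al.} \cite{DJLW26} recently lowered the exponent to $2/5$. Navier friction on both plates was treated in \cite{DNN22} and \cite{BN24}. These two works do not improve the exponent $1/2$ at fixed $\Pra$ and fixed slip length, and their refined bounds degenerate in the no-slip limit. For two no-slip plates, the bound of \cite{CNO16} is an improvement only if $\Pra$ grows with $\Ra$. To our knowledge, whenever a no-slip wall is present, the best exponent available at fixed $\Pra$ has remained $1/2$.

Here we prove that the rigid--free problem has no ultimate regime, with or without logarithmic corrections. We obtain the exponent $5/11$, both in a periodic layer and in a container with three no-slip walls.

We have two reasons for studying this problem. The first is that $\Nu/\sqrt{\Ra\,\Pra}$ is, to leading order, the rate of energy dissipation in free-fall units. Our bound therefore excludes anomalous dissipation, up to the no-slip walls and with no assumption on the size or structure of the solution. For general flows with no-slip walls this is a well-known open question, see \cite{Ka84}, and see \cite{BLN26} for conditional results away from the boundary.

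The second reason is the work of Lopes Filho and Nussenzveig Lopes \cite{LN22}, which builds on \cite{CLNS16}. They show that dissipation vanishes for forced flows on the torus by means of a differential inequality for the enstrophy. The force contributes a term proportional to the square root of the enstrophy, and the viscous term is exploited through a Gagliardo--Nirenberg inequality involving a norm which is controlled a priori. Following them, we use a differential inequality for the enstrophy. Once the vorticity is cut off near the slippery plate, the no-slip walls act on it only as an external force. The $L^p$ bound on vorticity used in \cite{LN22} is not available here; we interpolate with the kinetic energy to bound the transport term. We use another interpolation inequality, on an adjoint equation, to deal with friction at the slippery plate.

Several other ingredients are borrowed. The localization of $\Nu$ near a plate is taken from \cite{OS11,BN24}, and the use of vorticity gradients to bound the normal velocity is from \cite{WD11}. Dividing a differential inequality by a power of its unknown before averaging in time is a device of Foias, Guillop\'e and Temam \cite{FGT81}. Comparison functions for the vorticity under Navier conditions were used in \cite{CMR98,LNP05,DNN22}.

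\section{Preliminaries}

We write $(x,z)$ for the coordinates, $u=(v,w)$ for the velocity, $P$ for the pressure and $T$ for the temperature. The Boussinesq equations are
\begin{equation}\label{bous}
\left\{
\begin{array}{l}
\Pra^{-1}(\partial_t u+u\cdot\nabla u)+\nabla P=\Delta u+\Ra\,T e_z,\qquad \dv u=0,\\[2pt]
\partial_t T+u\cdot\nabla T=\Delta T,
\end{array}
\right.
\end{equation}
and the conditions at the plates are
\begin{equation}\label{bc}
\left\{
\begin{array}{ll}
T=1,\quad w=0,\quad \partial_z v=\alpha v, & \text{ at } z=0;\\
T=0,\quad u=0, & \text{ at } z=1.
\end{array}
\right.
\end{equation}
Here $\alpha\in[0,\infty)$ is the inverse of the slip length, and $\alpha=0$ is the stress-free condition. The symmetry $(z,w,T)\mapsto(1-z,-w,1-T)$ exchanges the plates, so it does not matter which of them slips.

Let $\Gamma\ge1$. We consider two domains. The \emph{layer} is $\Omega=(\mathbb R/\Gamma\mathbb Z)\times(0,1)$. The \emph{container} is $\Omega=(0,\Gamma)\times(0,1)$, with the additional conditions $u=0$ and $\partial_xT=0$ at $x=0$ and $x=\Gamma$.

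\begin{definition}\label{regsol}
A solution of \eqref{bous}--\eqref{bc} for $t\ge0$ is \emph{regular} if $0\le T\le1$, if
\[u,\,T\in L^2((0,\tau);H^2(\Omega))\cap H^1((0,\tau);L^2(\Omega))\quad\text{for every }\tau>0,\]
and if it is smooth on $[0,\infty)\times\overline\Omega$, except possibly at the corners of the container.
\end{definition}

By the standard two-dimensional theory, see for instance \cite{FMT87,CMR98}, data of finite energy with $0\le T\le1$ give rise to a global solution which is regular after any positive time. The long-time averages we study do not depend on the origin of time.

For $\tau>0$ we use the averages
\[
\overline f(z)=\frac1{\tau\Gamma}\int_0^\tau\!\!\int_0^\Gamma f(t,x,z)\dd x\dd t,\qquad
\av f=\int_0^1\overline f(z)\dd z,\qquad \av f_\partial=\overline f(0)+\overline f(1).
\]
If $f$ depends only on time, $[f]$ is its mean over $(0,\tau)$. The symbol $o(1)$ refers to $\tau\to\infty$ for a fixed solution, and ``large $\tau$'' means larger than a threshold which may depend on the solution.

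\begin{definition}
The \emph{Nusselt number} of a regular solution is
\[\Nu=\limsup_{\tau\to\infty}\av{wT-\partial_zT}=1+\limsup_{\tau\to\infty}\av{wT}.\]
\end{definition}

Throughout, we assume that $\Ra\ge3$ and $0<\Pra<\infty$, and we set
\[\sigma=\min\{1,\Pra\},\qquad \ell=\log(\Gamma\,\Ra)\ge1.\]
Our results are the following two theorems.

\begin{theorem}\label{layer}
There is an absolute constant $C$ such that, for every $\alpha\ge0$, every regular solution in the layer satisfies
\begin{equation}\label{main}
\Nu\le C\left(\frac{\Ra^5\log(\Gamma\,\Ra)}{\sigma^2}\right)^{1/11}+C\left(\frac{\alpha\,\Ra^3}{\sigma}\right)^{1/7}.
\end{equation}
\end{theorem}

\begin{theorem}\label{container}
Let $\alpha=0$. There is a constant $C_\Gamma$, depending only on $\Gamma$, such that every regular solution in the container satisfies
\[\Nu\le C_\Gamma\left(\frac{\Ra^5\log\Ra}{\sigma^2}\right)^{1/11}.\]
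\end{theorem}

\begin{remark}
In free-fall units the velocity is $\tilde u=u/\sqrt{\Ra\,\Pra}$ and the viscosity is $\nu=\sqrt{\Pra/\Ra}$. Fix $\Pra$ and $\Gamma$. By \eqref{budget} below, the theorems give, for small $\nu$,
\[
\limsup_{\tau\to\infty}\nu\av{|\nabla\tilde u|^2}\le\frac{\Nu}{\sqrt{\Ra\,\Pra}}
\le C_{\Pra,\Gamma}\Big((\nu|\log\nu|)^{1/11}+(\alpha\nu)^{1/7}\Big).
\]
Thus the mean dissipation vanishes as $\nu\to0$, uniformly over all solutions, provided that $\alpha\nu\to0$.
\end{remark}

From now on $C$ denotes an absolute constant, which may change from line to line. The vorticity $\omega=\curl u=\partial_xw-\partial_zv$ satisfies $\omega^2\le2|\nabla u|^2$ and
\begin{equation}\label{vort}
\cL\omega=\Ra\,\partial_xT,\qquad \omega=-\alpha v\ \text{ at } z=0,
\end{equation}
where
\[\cL=\Pra^{-1}(\partial_t+u\cdot\nabla)-\Delta.\]
We will use no information about the values of $\omega$ on the no-slip walls.

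\section{Proof of Theorem \ref{layer}}

We start from the classical balance laws. Set
\[E=\Ra\,\Nu,\qquad J=-\partial_zT|_{z=0}.\]
The heat flux $J$ is nonnegative, because $T\le1$.

\begin{lemma}\label{balances}
For a regular solution in either domain, $1\le\Nu<\infty$, and
\begin{equation}\label{absorb}
\|u(t)\|_{L^2(\Omega)}\le2\Ra\sqrt\Gamma
\end{equation}
for large $t$. For large $\tau$,
\begin{equation}\label{budget}
\av{|\nabla u|^2}+\alpha\overline{v^2}(0)\le E,\qquad \av{|\nabla T|^2}\le2\Nu.
\end{equation}
Moreover, for $0<\delta\le1$,
\begin{equation}\label{local}
\Nu=\limsup_{\tau\to\infty}\overline J\le\frac1\delta+\limsup_{\tau\to\infty}\frac1\delta\int_0^\delta\overline{|w|}\dd z.
\end{equation}
In particular,
\begin{equation}\label{howard}
\Nu\le2E^{1/3},\quad\text{that is,}\quad\Nu^2\le8\Ra.
\end{equation}
\end{lemma}

\begin{proof}
The energy identity reads
\[
\frac1{2\Pra}\frac{d}{dt}\|u\|_{L^2}^2+\|\nabla u\|_{L^2}^2+\alpha\int_0^\Gamma v^2|_{z=0}\dd x=\Ra\int_\Omega wT.
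\]
Its right-hand side is at most $\Ra\sqrt\Gamma\,\|u\|_{L^2}$, and $\|u\|_{L^2}\le\|\nabla u\|_{L^2}$ since $u=0$ at $z=1$. This gives \eqref{absorb}, and hence $\Nu<\infty$. Averaging the identity, we find
\[\limsup_{\tau\to\infty}\Big(\av{|\nabla u|^2}+\alpha\overline{v^2}(0)\Big)=\Ra(\Nu-1).\]
Therefore $\Nu\ge1$ and the first bound in \eqref{budget} holds.

Integrating the temperature equation below height $z$ gives
\begin{equation}\label{flux}
\overline{wT-\partial_zT}(z)=\overline J+o(1),
\end{equation}
uniformly in $z$, so $\Nu=\limsup\overline J$. Multiplying the same equation by $T$ gives $\av{|\nabla T|^2}=\overline J+o(1)$, which yields the second bound in \eqref{budget}. To obtain \eqref{local}, average \eqref{flux} over $0<z<\delta$ and use $0\le T\le1$. Finally, $\overline{|w|}(z)\le(zE)^{1/2}$ for large $\tau$, so \eqref{howard} follows from \eqref{local} with $\delta=E^{-1/3}$.
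\end{proof}

We shift the origin of time so that \eqref{absorb} holds for all $t\ge0$. Both theorems are immediate if $\Nu<2$, and they follow from \eqref{howard} if $\sigma<1/\Ra$. We therefore assume that
\begin{equation}\label{wlog}
\Nu\ge2,\qquad \sigma\ge1/\Ra.
\end{equation}

The next lemma reduces the problem to an estimate for the vorticity near $z=0$. For $s>0$ let
\[A(s)=\frac1s\int_0^{\min\{s,1\}}\overline{|\omega|}\dd z.\]
By \eqref{budget} and the Cauchy--Schwarz inequality, for large $\tau$,
\begin{equation}\label{trivial}
A(s)\le(2E/s)^{1/2}\quad\text{for all }s>0.
\end{equation}

\begin{lemma}\label{green}
In the layer, for $0<\delta\le1$,
\[\frac1\delta\int_0^\delta\overline{|w|}\dd z\le C\delta\int_\delta^\infty A(s)\frac{\dd s}s.\]
\end{lemma}

\begin{proof}
We have $\Delta w=\partial_x\omega$, with $w=0$ on both plates. The Dirichlet Green function of $-\Delta$ in $\mathbb R\times(0,1)$ is
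\[G(x,z,z')=\frac1{4\pi}\log\frac{\cosh\pi x-\cos\pi(z+z')}{\cosh\pi x-\cos\pi(z-z')}.\]
Extending $\omega$ periodically, we get
\[w(x,z)=-\int_0^1\!\!\int_{\mathbb R}\partial_xG(x-x',z,z')\,\omega(x',z')\dd x'\dd z'.\]
The function $G$ is even in $x$ and decreases to $0$ as $|x|$ grows. Hence, for $z\ne z'$,
\[
\int_{\mathbb R}|\partial_xG|\dd x=2G(0,z,z')=\frac1\pi\log\frac{\sin(\pi(z+z')/2)}{\sin(\pi|z-z'|/2)}\le\frac1\pi\log\frac{z+z'}{|z-z'|},
\]
where we used that $\theta^{-1}\sin\theta$ decreases on $(0,\pi)$. The mean of the last expression over $0<z<\delta$ is at most $C\min\{1,\delta/z'\}$. Thus
\[\frac1\delta\int_0^\delta\overline{|w|}\dd z\le C\int_0^1\min\{1,\delta/z'\}\,\overline{|\omega|}(z')\dd z'.\]
Now write $\min\{1,\delta/z'\}=\delta\int_{\max\{\delta,z'\}}^\infty s^{-2}\dd s$ and apply Fubini's theorem.
\end{proof}

Inserting \eqref{trivial} in Lemma \ref{green} only recovers the exponent $1/2$. To do better we will write $|\omega|\le\xi+\rho$, where $\rho$ accounts for the vorticity created by friction at $z=0$, and $\xi$ vanishes there. The estimate for $\xi$ is the central one. We state it locally, so that it also applies in the container.

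Let $Q=(-2,2)\times(0,1)$ and $Q'=(-1,1)\times(0,1/2)$. Fix $\eta\in C^\infty(\overline Q)$ with $0\le\eta\le1$, equal to $1$ on $Q'$, and vanishing near the three sides $x=\pm2$ and $z=1$. We denote by $W^{2,1}_q$ the parabolic Sobolev space, with two space derivatives and one time derivative in $L^q$.

\begin{proposition}\label{enstrophy}
Let $u\in C([0,\tau];H^1(Q))$ be divergence-free and smooth on $[0,\tau]\times\operatorname{supp}\eta$. Set $\omega=\curl u$ and $g=\cL\omega$. Assume that:
\begin{enumerate}
\item $\|u(t)\|_{L^2(Q)}\le U$ for $0\le t\le\tau$, where $U\ge1$;
\item $\rho\in W^{2,1}_q((0,\tau)\times Q)$ for all $q<\infty$, $\cL\rho=0$, $\rho\ge0$, and $\rho\ge|\omega|$ at $z=0$.
\end{enumerate}
Define
\[
\xi=(|\omega|-\rho)_+,\qquad X(t)=\|\nabla(\eta\xi)\|_{L^2(Q)},\qquad D(t)=\|u\|_{H^1(Q)}.
\]
Then, for every $p\ge4+\log(U/\sigma)$,
\begin{equation}\label{Xbound}
[X]^2\le C\big(1+[D]\big)\left(\frac{\sqrt p}{\sigma}[D^2]+\big[\|\eta g\|_{L^2(Q)}\big]+\frac{1+D(0)}{\sigma\tau}\right).
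\end{equation}
\end{proposition}

\begin{proof}
All norms are taken over $Q$. Let $\zeta=\eta\xi$, which belongs to $H^1_0(Q)$, and let $y=\|\zeta\|_{L^2}$. Since $\xi\le|\omega|$, we have $y\le\|\xi\|_{L^2}\le CD$. We proceed in two steps, the first of which is a differential inequality for the local enstrophy $y^2$.

\begin{step}\label{s1}
For almost every $t$,
\begin{equation}\label{ode1}
\frac1{2\Pra}\frac{d}{dt}y^2+X^2\le\frac{C\sqrt p}{\sigma}D^{2-2/p}X^{2/p}y^{1-2/p}+CD^2+\|\eta g\|_{L^2}\,y.
\end{equation}
\end{step}

\noindent{\it Proof of Step \ref{s1}:}
Let $\xi_\pm=(\pm\omega-\rho)_+$. These functions vanish at $z=0$. As $\rho\ge0$, we have $\xi_+\xi_-=0$ and $\xi=\xi_++\xi_-$. Multiply the equation $\cL(\pm\omega-\rho)=\pm g$ by $\eta^2\xi_\pm$, integrate by parts, and add the two identities. There are no boundary terms, and $\nabla\xi\cdot\nabla(\eta^2\xi)=|\nabla\zeta|^2-\xi^2|\nabla\eta|^2$. We obtain
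\begin{align}
\frac1{2\Pra}\frac{d}{dt}y^2+X^2
&=\frac1{\Pra}\int_Q\zeta\,\xi\,u\cdot\nabla\eta+\int_Q\xi^2|\nabla\eta|^2+\int_Q\eta^2g\,(\xi_+-\xi_-)\nonumber\\
&\le\frac C\sigma D\,\|u\zeta\|_{L^2}+CD^2+\|\eta g\|_{L^2}\,y.\label{raw}
\end{align}

We use the Gagliardo--Nirenberg inequality in the form
\begin{equation}\label{GN}
\|f\|_{L^q}\le C\sqrt q\,\|f\|_{L^2}^{2/q}\|f\|_{H^1}^{1-2/q},\qquad 2\le q<\infty,
\end{equation}
with $C$ independent of $q$. For $\mathbb R^2$ this is in \cite{Oz95}, and the case of $Q$ follows by extension. Since $U^{2/p}\le e^2$, it gives $\|u\|_{L^p}\le C\sqrt p\,D^{1-2/p}$. With $q=4$ and the Poincar\'e inequality it gives $\|\zeta\|_{L^4}^2\le CyX$. As $p\ge4$, H\"older's inequality now yields
\[
\|u\zeta\|_{L^2}\le\|u\|_{L^p}\|\zeta\|_{L^2}^{1-4/p}\|\zeta\|_{L^4}^{4/p}\le C\sqrt p\,D^{1-2/p}y^{1-2/p}X^{2/p}.
\]
Substituting this in \eqref{raw} proves \eqref{ode1}.

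\vspace{6pt}

The first term on the right of \eqref{ode1} is cubic, while the energy balance controls only the mean of $D^2$. We remove the extra power by dividing by the square root of the enstrophy.

\begin{step}\label{s2}
The function $Y=(1+y^2)^{1/2}$ satisfies
\begin{equation}\label{ode2}
\frac1{\Pra}\frac{dY}{dt}+\frac{X^2}{2Y}\le\frac{C\sqrt p}\sigma D^2+\|\eta g\|_{L^2}.
\end{equation}
\end{step}

\noindent{\it Proof of Step \ref{s2}:}
Divide \eqref{ode1} by $Y$, and let $K=C\sqrt p/\sigma$ be the coefficient of the first term on its right-hand side. Since $Y\ge\max\{1,y\}$, Young's inequality gives
\[
\frac{KD^{2-2/p}X^{2/p}y^{1-2/p}}{Y}\le K(D^2)^{1-1/p}\Big(\frac{X^2}Y\Big)^{1/p}\le\frac1p\frac{X^2}Y+K^{p/(p-1)}D^2.
\]
We have $p-1\ge3+\log(1/\sigma)$, so $K^{1/(p-1)}\le C$. The other two terms, divided by $Y$, are at most $CD^2+\|\eta g\|_{L^2}$. This proves \eqref{ode2}.

\vspace{6pt}

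Finally, average \eqref{ode2} over $(0,\tau)$ and drop the positive term containing $Y(\tau)$. Since $Y\le1+CD$, this bounds $[X^2/Y]$ by a constant times the last factor in \eqref{Xbound}. The proposition then follows from $[X]^2\le[Y]\,[X^2/Y]$.
\end{proof}

We return to the layer and choose $\rho$. Let $\rho_*=(1+(1-z)\omega^2)^{1/2}$, which is smooth, and let $\rho$ solve
\begin{equation}\label{rho}
\cL\rho=0\ \text{ in }(0,\infty)\times\Omega,\qquad \rho=\rho_*\ \text{ on the plates and at }t=0.
\end{equation}
The difference $\rho-\rho_*$ solves a linear parabolic problem with smooth coefficients, smooth source and zero data. Hence $\rho\in W^{2,1}_q$ on bounded time intervals, for all $q<\infty$, see \cite[Chapter IV, \S9]{LSU68}. By the maximum principle $\rho\ge1$. Clearly $\rho\ge|\omega|$ at $z=0$. Also, by \eqref{vort} and \eqref{budget}, for large $\tau$,
\begin{equation}\label{rhowall}
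\av{\rho^2}_\partial=2+\alpha^2\overline{v^2}(0)\le2+\alpha E.
\end{equation}

The bound \eqref{rhowall} does not pass directly to the interior, because the flow may draw fluid from those parts of the plate where $\rho$ is large. The next proposition limits this effect. It is not needed when $\alpha=0$, since one may then take $\rho=0$.

\begin{proposition}\label{wall}
Let $\mu=(E/\sigma^2)^{1/3}$. For large $\tau$, the solution of \eqref{rho} satisfies
\[
\frac1s\int_0^s\overline\rho\dd z\le C(\mu s)^{3/4}(1+\alpha E)^{1/2}\quad\text{for all }s\in[1/\mu,1].
\]
\end{proposition}

\begin{proof}
Let $\cL^*=-\Pra^{-1}(\partial_t+u\cdot\nabla)-\Delta$, and let $\chi$ solve the backward problem
\[
\cL^*\chi+\mu^2\chi=0\ \text{ in }(0,\tau)\times\Omega,\qquad\chi=1\ \text{ on the plates and at }t=\tau.
\]
As above, $\chi\in W^{2,1}_q$ for all $q<\infty$, and $0\le\chi\le1$. In particular the outward normal derivative $m=\partial_n\chi$ is nonnegative. We take $\tau\ge1/\Pra$, and large enough for \eqref{budget} to hold.

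We first bound $m$ by an enstrophy-type estimate for $\chi$, in which we interpolate with the norm given by the maximum principle. For related bounds on temperature gradients see \cite{Se13}.

\begin{step}\label{s3}
We have $\av{m^3}_\partial\le C\mu^3$.
\end{step}

\noindent{\it Proof of Step \ref{s3}:}
Set $H=\av{|\Delta\chi|^2}$. The plates are flat and $\chi$ is constant on them, so $\av{|\nabla^2\chi|^2}=H$. Integration by parts gives
\[
\av{|\nabla\chi|^4}=\big\langle(1-\chi)\dv(|\nabla\chi|^2\nabla\chi)\big\rangle\le3\av{|\nabla\chi|^4}^{1/2}H^{1/2},
\]
and thus $\av{|\nabla\chi|^4}\le9H$. By Rolle's theorem, $\partial_z\chi$ vanishes somewhere on each vertical segment joining the plates. Integrating $\partial_z|\partial_z\chi|^3$ from that point to both ends, we get
\begin{equation}\label{mH}
\av{m^3}_\partial\le3\av{|\partial_z\chi|^2|\partial_z^2\chi|}\le9H.
\end{equation}

Write the equation for $\chi$ as
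\begin{equation}\label{heq}
\Pra^{-1}(\partial_t\chi+u\cdot\nabla\chi)=h,\qquad h=-\Delta\chi+\mu^2\chi.
\end{equation}
Averaging \eqref{heq} and using \eqref{mH}, we find
\begin{equation}\label{chimean}
\mu^2\av\chi\le\av m_\partial+\frac1{\Pra\,\tau}\le CH^{1/3}+1.
\end{equation}
Next multiply \eqref{heq} by $h$. On the plates $\chi$ is constant and $u\cdot\nabla\chi=0$, so
\[
\Pra\int_\Omega h^2=\frac12\frac d{dt}\int_\Omega\big(|\nabla\chi|^2+\mu^2\chi^2\big)+\sum_{i,j}\int_\Omega\partial_i\chi\,\partial_iu_j\,\partial_j\chi.
\]
Since $\chi(\tau)=1$ and $E^{1/2}/\Pra\le\mu^{3/2}$, averaging gives
\[\av{h^2}\le\mu^2+3\mu^{3/2}H^{1/2}.\]
Together with \eqref{chimean} and $\chi^2\le\chi$, this implies
\[
H\le2\av{h^2}+2\mu^4\av{\chi^2}\le C\big(\mu^{3/2}H^{1/2}+\mu^2H^{1/3}+\mu^2\big).
\]
As $\mu\ge1$, Young's inequality gives $H\le C\mu^3$, and the claim follows from \eqref{mH}.

\begin{step}\label{s4}
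Let $f=\rho^{2/3}$ and $F=\mu(1+\alpha E)^{2/3}$. For large $\tau$,
\[\mu^2\av{\chi^2f^2}+\big\langle|\nabla((1-\chi)f)|^2\big\rangle\le CF.\]
\end{step}

\noindent{\it Proof of Step \ref{s4}:}
Let $\Psi=1-\chi^2$. The chain rule gives
\[\cL(f^2)=-|\nabla f|^2,\qquad\cL^*\Psi=2\mu^2\chi^2+2|\nabla\chi|^2.\]
The function $\Psi$ vanishes at $t=\tau$ and on the plates, where $\partial_n\Psi=-2m$. Green's identity for the pair $f^2$, $\Psi$ therefore reads
\[
2\mu^2\av{\chi^2f^2}+2\av{f^2|\nabla\chi|^2}+\av{\Psi|\nabla f|^2}
=2\av{mf^2}_\partial+\frac1{\Pra\,\tau\Gamma}\int_\Omega\Psi f^2\Big|_{t=0}.
\]
The last term is $o(1)$, because $0\le\Psi\le1$ and $f$ does not depend on $\tau$. By Step \ref{s3} and \eqref{rhowall},
\[\av{mf^2}_\partial\le\av{m^3}_\partial^{1/3}\av{\rho^2}_\partial^{2/3}\le CF.\]
The claim follows, since $(1-\chi)^2\le\Psi$ implies that
\[|\nabla((1-\chi)f)|^2\le2\Psi|\nabla f|^2+2f^2|\nabla\chi|^2.\]

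\vspace{6pt}

The function $(1-\chi)f$ vanishes at $z=0$, so Step \ref{s4} gives $\overline{(1-\chi)^2f^2}(z)\le CFz$. Since $f^2\le2(1-\chi)^2f^2+2\chi^2f^2$, we deduce, for $1/\mu\le s\le1$, that
\[
\frac1s\int_0^s\overline{\rho^{4/3}}\dd z\le CF\Big(s+\frac1{\mu^2s}\Big)\le CFs.
\]
Jensen's inequality now gives the proposition.
\end{proof}

It remains to put the estimates together. Extend the solution periodically in $x$. For each $x_0\in[0,\Gamma]$, apply Proposition \ref{enstrophy} in $(x_0,0)+Q$, with $\rho$ given by \eqref{rho} and $g=\Ra\,\partial_xT$. By \eqref{absorb} and \eqref{wlog} we may take
\begin{equation}\label{Up}
U=4\Ra\sqrt\Gamma,\qquad p=8\ell.
\end{equation}
Since $u=0$ at $z=1$, we have $D\le C\|\nabla u\|_{L^2((x_0,0)+Q)}$. By \eqref{budget}, the mean over $x_0$ of $[D^2]$ is at most $CE$, and that of $[\|\eta g\|_{L^2}]$ is at most $C\Ra\,\Nu^{1/2}\le CE$. Also, $D(0)$ is bounded uniformly in $x_0$. Take the square root of \eqref{Xbound}, average over $x_0$, and use the Cauchy--Schwarz inequality. For large $\tau$ we obtain
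\[
\frac1\Gamma\int_0^\Gamma[X]\dd x_0\le CB_1,\qquad B_1=\ell^{1/4}\sigma^{-1/2}E^{3/4}.
\]
The function $\eta\xi$ vanishes at $z=0$, so $\int_{-1}^1\xi(t,x_0+x,z)\dd x\le\sqrt{2z}\,X$ for $z\le1/2$. Averaging in $t$ and $x_0$ gives
\begin{equation}\label{xiprofile}
\overline\xi(z)\le CB_1z^{1/2},\qquad 0\le z\le1/2.
\end{equation}

Let $B_2=\mu^{3/4}(1+\alpha E)^{1/2}$. We claim that, for large $\tau$,
\begin{equation}\label{improved}
A(s)\le CB_1s^{1/2}+CB_2s^{3/4}\quad\text{for all }s\ge1/\mu.
\end{equation}
For $s\le1/2$ this follows from $|\omega|\le\xi+\rho$, \eqref{xiprofile} and Proposition \ref{wall}. For $s>1/2$ it follows from \eqref{trivial}, because $B_1\ge E^{1/2}$. Combining \eqref{improved} with \eqref{trivial}, we get
\begin{align*}
\int_{1/\mu}^\infty A(s)\frac{\dd s}s
&\le C\int_0^\infty\Big(\min\{B_1s^{1/2},(E/s)^{1/2}\}+\min\{B_2s^{3/4},(E/s)^{1/2}\}\Big)\frac{\dd s}s\\
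&\le CB_1^{1/2}E^{1/4}+CB_2^{2/5}E^{3/10}\\
&=C\ell^{1/8}\sigma^{-1/4}E^{5/8}+C\sigma^{-1/5}E^{2/5}(1+\alpha E)^{1/5}\le CS,
\end{align*}
where
\[S=\ell^{1/8}\sigma^{-1/4}E^{5/8}+(\alpha/\sigma)^{1/5}E^{3/5}.\]

Choose $\delta=2/\Nu$. By \eqref{howard} and \eqref{wlog}, we have $1/\mu\le E^{-1/3}\le\delta\le1$. Then \eqref{local} and Lemma \ref{green} give $\Nu\le\Nu/2+CS/\Nu$, so $\Nu^2\le CS$. Recall that $E=\Ra\,\Nu$. According to which term of $S$ is larger, we find that
\[
\Nu^{16}\le C\ell\,\sigma^{-2}\Ra^5\Nu^5\qquad\text{or}\qquad\Nu^{10}\le C\alpha\,\sigma^{-1}\Ra^3\Nu^3.
\]
In either case \eqref{main} holds, and Theorem \ref{layer} is proved. \qed

\section{Proof of Theorem \ref{container}}

In the container the stress-free plate meets the no-slip walls. We cover it by intervals whose length is comparable to their distance from these walls, and we apply Proposition \ref{enstrophy} at the scale of each interval. We continue to assume \eqref{absorb} for all $t\ge0$, as well as \eqref{wlog}. Set $r_0=E^{-1/2}$, and note that $r_0<1/2$.

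\begin{lemma}\label{interval}
Let $x_0\in[r_0,\Gamma-r_0]$ and $r=\min\{1,x_0/3,(\Gamma-x_0)/3\}$. Then, for large $\tau$,
\[
\Big[\int_{|x-x_0|<r/4}J\dd x\Big]\le C\ell^{1/16}\sigma^{-1/8}(r^2\Gamma E)^{5/16}.
\]
\end{lemma}

\begin{proof}
Let $Q_r=(x_0,0)+rQ\subset\Omega$. Either $r=1$, and $Q_r$ reaches the no-slip plate, or $Q_r$ lies within distance $5r$ of a side wall. In both cases the Poincar\'e inequality gives $\|u\|_{L^2(Q_r)}\le5r\|\nabla u\|_{L^2(\Omega)}$.

Replace $u$ and $T$ by
\[r\,u(r^2t,x_0+rx,rz)\quad\text{and}\quad T(r^2t,x_0+rx,rz),\]
and $\tau$ by $\tau/r^2$, keeping the same notation. The new functions solve \eqref{bous} in $Q$, with the same $\Pra$ and with $r^3\Ra$ in place of $\Ra$. This change preserves the $L^2$ norms of $u$ and $\nabla T$, as well as the heat flux through corresponding intervals. Set $\mathcal E=26r^2\Gamma E$. As $r\ge r_0/3$, we have $\mathcal E\ge1$. By \eqref{budget},
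\[
[D^2]\le\mathcal E,\qquad\big[\|\eta g\|_{L^2}\big]\le r^3\Ra\,(2\Gamma\,\Nu)^{1/2}\le\mathcal E.
\]
Since $\omega=0$ at $z=0$, Proposition \ref{enstrophy} applies with $\rho=0$ and with $U$, $p$ as in \eqref{Up}. Now $X=\|\nabla(\eta\omega)\|_{L^2(Q)}$, and for large $\tau$ we get $[X]\le C\ell^{1/4}\sigma^{-1/2}\mathcal E^{3/4}$. Consequently
\begin{equation}\label{Sr}
\big[D^{1/2}(X+D)^{1/2}\big]\le CS_r,\qquad S_r=\ell^{1/8}\sigma^{-1/4}\mathcal E^{5/8}\ge1.
\end{equation}

Let $I=(-1/2,1/2)$. We have $\Delta w=\partial_x(\eta\omega)$ in $Q'$ and $w=0$ at $z=0$. The local $H^2$ estimate at a flat boundary gives $\|w\|_{H^2(I\times(0,1/4))}\le C(X+D)$. By the multiplicative trace inequality, $\|\partial_zw(\cdot,z)\|_{L^2(I)}^2\le CD(X+D)$ for $0<z<1/4$. For these $z$ we thus have
\begin{equation}\label{traces}
\|w(\cdot,z)\|_{L^2(I)}\le Cz\,D^{1/2}(X+D)^{1/2},\qquad\|v(\cdot,z)\|_{L^2(I)}\le CD,
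\end{equation}
the second bound being the usual trace inequality.

Fix $\phi\in C_c^\infty(I)$ with $0\le\phi\le1$ and $\phi=1$ on $[-1/4,1/4]$. For $0<\delta\le1/4$, test the temperature equation with $\varphi=\phi(x)(1-z/\delta)_+$. This gives
\begin{equation}\label{test}
\int\varphi(x,0)\,J\dd x=\frac d{dt}\iint\varphi T-\iint T\,u\cdot\nabla\varphi+\iint\nabla T\cdot\nabla\varphi.
\end{equation}
The last integral equals
\[\frac1\delta\int\phi\,\big(1-T|_{z=\delta}\big)\dd x-\iint T\,\partial_x^2\varphi,\]
which is at most $C/\delta$. By \eqref{traces}, the middle term in \eqref{test} is at most $C\delta D^{1/2}(X+D)^{1/2}$. Average \eqref{test} in time, and use \eqref{Sr} and $J\ge0$. For large $\tau$ we find
\[\Big[\int_{-1/4}^{1/4}J\dd x\Big]\le\frac C\delta+C\delta S_r.\]
The choice $\delta=S_r^{-1/2}/4$ gives the lemma.
\end{proof}

We go back to the original variables. The segment $[r_0,\Gamma-r_0]$ can be covered by finitely many of the intervals in Lemma \ref{interval}, using at most $C\Gamma$ with $r=1$ and, for each $j\ge0$, at most $C$ with $2^{-j-1}\le r<2^{-j}$. For such a cover $\sum r^{5/8}\le C\Gamma$. Hence, for large $\tau$,
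\begin{equation}\label{middle}
\Big[\int_{r_0}^{\Gamma-r_0}J\dd x\Big]\le C_\Gamma\,\ell^{1/16}\sigma^{-1/8}E^{5/16}.
\end{equation}

To treat the corner at the origin, fix a smooth $\psi\ge0$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. The side wall is impermeable and insulated, so \eqref{test} holds with $\varphi=\psi(x/r_0)\psi(z/r_0)$. We have $\|\nabla\varphi\|_{L^2}\le C$ and, by the no-slip condition, $\|u\|_{L^2((0,2r_0)^2)}\le2r_0\|\nabla u\|_{L^2(\Omega)}$. Using \eqref{budget} and \eqref{howard}, we obtain, for large $\tau$,
\[
\Big[\int_0^{r_0}J\dd x\Big]\le Cr_0(\Gamma E)^{1/2}+C(\Gamma\,\Nu)^{1/2}\le C_\Gamma E^{1/6}.
\]
The same bound holds at the other corner. Adding these to \eqref{middle} and recalling \eqref{local}, we arrive at
\[\Nu\le C_\Gamma\,\ell^{1/16}\sigma^{-1/8}(\Ra\,\Nu)^{5/16}.\]
Therefore $\Nu^{11}\le C_\Gamma\,\sigma^{-2}\Ra^5\log\Ra$, which is Theorem \ref{container}. \qed

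\section{Conclusion}

We never estimate the boundary layers at the no-slip walls. The energy dissipated there is supplied by buoyancy, the work of buoyancy is fixed by the heat flux, and all the heat has to cross the slippery plate. A flux of order $\Ra^{1/2}$ would require intense vorticity in a thin layer along that plate. Proposition \ref{enstrophy} shows that the bulk cannot deliver this vorticity as fast as viscosity destroys it. Proposition \ref{wall} shows that friction cannot create it in place, unless the slip length is of order $\Ra^{-1/2}$ or smaller.

We do not claim that the exponent $5/11$ is sharp, and it would be interesting to know whether the exponent $2/5$ of \cite{DJLW26} persists in the rigid--free problem. The case of two no-slip plates remains open. The right-hand side of \eqref{main} reaches $\Ra^{1/2}$ precisely when $\alpha\sim\Ra^{1/2}$, that is, when the slip length is comparable to the thickness $\nu$ of the layer in Kato's criterion \cite{Ka84}.

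\end{document}
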